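\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{fact}{Fact}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\title{Random Solid Partitions near their Frozen Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

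\begin{document}
\maketitle

\begin{abstract}
We determine how the limit shape of a uniform random solid partition meets the coordinate hyperplanes: at diagonal distance $d$ from the frozen boundary, its height is asymptotic to $\pi d/\log(1/d)$, with the same constant at every point. This law replaces the exponent $3/2$ of plane partitions. It comes from the entropic repulsion in a stack of non-crossing lozenge surfaces at mean distance $a$, whose free energy we show to be $e^{-\pi a+o(a)}$.
\end{abstract}

\section*{Introduction}

A \emph{solid partition} of $n$ is an array of non-negative integers
\[
 \lambda=(\lambda_{ijk})_{i,j,k\geq1},
\]
non-increasing in each index, with sum $n$. Piling $\lambda_{ijk}$ unit hypercubes above the site $(i,j,k)$ gives its \emph{diagram}, a subset of $\R_+^4$ of volume $n$. Arrays with one or two indices give Young diagrams and plane partitions.

Choose $\lambda$ uniformly and shrink its diagram by $n^{1/4}$. The result approaches the region under the graph of a deterministic function $\cL$, which vanishes beyond a surface called the frozen boundary. Our main result is that, near this surface,
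\begin{equation}\label{eq:main}
 \cL(x)\sim\frac{\pi\,d(x)}{\log(1/d(x))},
\end{equation}
where $d(x)>0$ is such that $x+d(x)(1,1,1)$ lies on the frozen boundary.

In lower dimensions, limit shapes come from exact formulas. For Young diagrams one finds Vershik's curve \cite{V}. Beltoft, Boutillier and Enriquez \cite{BBE} derived from Gaussian polynomials the shape and fluctuations in a box, where the shape is again an arc of that curve. For plane partitions one finds the surface of Cerf and Kenyon \cite{CK} and Okounkov and Reshetikhin \cite{OR}. It leaves the coordinate planes like $d^{3/2}$, which is the Pokrovsky--Talapov law \cite{PT}.

MacMahon's product formula fails for solid partitions \cite{ABMM}, and no substitute is known. Sheffield \cite{Sh} and Lammers \cite{L} proved a variational principle with a non-explicit surface tension. Kalita and Rolen \cite{KR} recently used it to show that the number of solid partitions of $n$ is $\exp((\alpha+o(1))n^{3/4})$ for some constant $\alpha$. Shlosman \cite{Shl} had proposed a Wulff construction for the limit shape, and we deduce its validity from these works in Theorem~\ref{thm:shape}. To our knowledge, \eqref{eq:main} is the first sharp asymptotic formula for this shape.

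Most of our work concerns the level surfaces of $\lambda$. They are lozenge tilings which may not cross, and near the frozen boundary they are far apart. The repulsion between such surfaces was discussed by Fisher and Fisher \cite{FF}, and by Bricmont, El Mellouki and Fr\"ohlich \cite{BEF}, who studied the simpler problem of one surface between rigid walls. These works suggest an exponential decay in the distance. Adhikari, Gheissari and Peled \cite{AGP} have recently described stacks of flat surfaces at low temperature. Our surfaces are rough, and Theorem~\ref{thm:rep} gives the exact rate of decay, which does not depend on their slope.

Several tools are adapted from earlier work. Exchanging two tilings inside a loop is a form of Sheffield's cluster swap, used in a related way by Laslier \cite{Las}. The approximate inverse of Section~\ref{sec:mom} follows an idea of Dub\'edat \cite{D}. High points are found by the truncated second moment method \cite{BDG,Ki}. We do not obtain the shape in the bulk, nor the fluctuations around it.

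Sections~\ref{sec:model} and~\ref{sec:comb} recall the variational principle and describe the level surfaces. Section~\ref{sec:mom} gives the exponential moments of one surface, and Section~\ref{sec:shape} identifies the limit shape. The repulsion is computed in Section~\ref{sec:rep}, and \eqref{eq:main} follows in Section~\ref{sec:edge}.

\section{Presentation of the model}\label{sec:model}

Let $\one=(1,1,1,1)$. We normalize the measure $\mathrm dy$ on $\one^\perp$ so that $(y,t)\mapsto y+t\one$ sends $\mathrm dy\dd t$ to Lebesgue measure. The union of a diagram with the complement of $\R_+^4$ is bounded by the graph $\{y+u(y)\one\}$ of a Lipschitz function $u$ on $\one^\perp$, with
\[
 u(y)\geq u_0(y):=-\min_i y_i,\qquad \nu_u:=\tfrac14\one-\nabla u\in\R_+^4 .
\]
We call any such function a \emph{profile}. It is \emph{bounded} if $u-u_0$ has compact support.

Let $\nu\in\R_+^4$ have coordinate sum $1$. Count the order ideals of $\Z^4$ which agree with the half-space $\nu\cdot y\leq0$ outside a large parallelepiped of lattice lines parallel to $\one$. The \emph{entropy} $S(\nu)$ is the limit of the logarithm of this number, divided by the number of lines. We extend $S$ to $\R^4_+$ by homogeneity of degree one, and set
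\[
 \Ent(u)=\int S(\nu_u)\dd y,\qquad \Vol(u)=\int(u-u_0)\dd y .
\]

\begin{fact}[\cite{Sh}, {\cite[Section 8]{L}}]\label{f:ldp}
The function $S$ is continuous, concave, symmetric and non-negative, and it vanishes on the axes. Let $\mathcal F$ be a uniformly closed set of profiles of subsets of $[0,R]^4$. The number of diagrams whose profile, after shrinking by $N$, belongs to $\mathcal F$ is at most $\exp(N^3(\sup_{\mathcal F}\Ent+o(1)))$.
\end{fact}

\begin{fact}[\cite{KR}]\label{f:kr}
Let $A_*$ be the supremum of $\Ent-\Vol$ over bounded profiles.
\begin{enumerate}
\item[(i)] We have $0<A_*<\infty$, and the logarithm of the number of solid partitions of $n$ is asymptotic to $4(A_*/27)^{1/4}n^{3/4}$.
\item[(ii)] For every integer $M\geq1$, there is a map sending each diagram $I$ of volume $n$ to a diagram $J\subset I\cap[0,M]^4$, whose fibres have at most $\exp(6nt+6\zeta(4)t^{-3}e^{-Mt})$ elements for every $t>0$.
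\end{enumerate}
\end{fact}

Part (i) combines Theorems 1.1 and 1.2 and Proposition 4.1 of \cite{KR}. For (ii), the proof of their Proposition 5.1 encodes $I$ by $J$ and two arrays $(a_i)$ of non-negative integers, indexed by the $i\in\Z_{>0}^3$ outside $[1,M]^3$, with $\sum|i|_1a_i\leq3n$. The second inequality of that proposition bounds the number of such arrays.

\section{Combinatorics of the layers}\label{sec:comb}

A \emph{height function} is a map $h:\Z^2\to\Z$ whose increments along $e_1$, $e_2$ and $e_1+e_2$ belong to $\{0,1\}$. Maxima and minima of height functions are height functions. An ideal $I$ of $\Z^4$ is described by its \emph{layers}
\[
 h_j(x)=\min\{k:\ (x_1-k,x_2-k,-k,j)\in I\}.
\]
When finite, they are height functions, and the only constraint between them is $h_j\leq h_{j+1}$.

Let $T=\{p\in\R_+^3:p_1+p_2+p_3=1\}$, and write $s=(p_1,p_2)$. The half-space with normal $(p,a)$ has layers $\lceil s\cdot x+aj\rceil$. Let $\Sigma(N,\eta)$ be the set of stacks $h_1\leq\dots\leq h_N$ of height functions on $\Lambda_N=\{1,\dots,N\}^2$ with $|h_j(x)-s\cdot x-aj|\leq\eta N$. For $p$ in the interior of $T$ and $a>0$,
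\begin{equation}\label{eq:stack}
 \log|\Sigma(N,\eta)|=N^3\big(S(p,a)+o(1)\big)\qquad(N\to\infty,\text{ then }\eta\to0).
\end{equation}
This standard reformulation is explained in the appendix.

Likewise, the number of single height functions within $\eta N$ of $s\cdot x$ is $\exp(N^2(S_2(p)+o(1)))$, where $S_2$ is the entropy of lozenge tilings \cite{CKP}. It is continuous on $T$, it vanishes on $\partial T$, and \cite{KOS}
\begin{equation}\label{eq:ronkin}
 \cR(x):=\max_{p\in T}\big(S_2(p)-p\cdot x\big)
 =\iint_{[0,2\pi]^2}\log\big|e^{-x_1}+e^{-x_2+i\alpha}+e^{-x_3+i\beta}\big|\frac{\mathrm d\alpha\dd\beta}{4\pi^2}.
\end{equation}
The \emph{free energy of repulsion} is
\[
 F(p,a)=S_2(p)-S(p,a)\geq0 .
\]
It is non-increasing in $a$, because $S(p,\cdot)$ is concave and non-negative on a half-line.

In the rest of this section and in Sections~\ref{sec:mom} and~\ref{sec:rep}, $p$ stays in a compact subset of the interior of $T$, on which constants may depend.

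Set $\varphi(x)=h(x)-s\cdot x$ and
\[
 b_1(x)=h(x+e_1)-h(x),\quad b_2(x)=h(x+e_1+e_2)-h(x+e_1),\quad u_1=-e_2,\quad u_2=e_1 .
\]
Match the triangle $x+\{0,e_1,e_1+e_2\}$ with the triangle $x+u_j+\{0,e_2,e_1+e_2\}$ if $b_j(x)=1$, and with $x+\{0,e_2,e_1+e_2\}$ if $b(x)=0$. This is the usual bijection between height functions modulo constants and dimer covers of the honeycomb lattice. Put
\[
 c_j=\frac{\sin\pi p_j}{\sin\pi p_3},\qquad \omega_j=e^{i\pi s\cdot u_j},\qquad\text{so that}\qquad c_1\omega_1+c_2\omega_2=1 .
\]
For a finitely supported $\theta:\Z^2\to\R^2$, define
\[
 (K_\theta f)(x)=f(x)-\sum_{j=1,2}c_je^{\theta_j(x)}f(x+u_j),\qquad V=K_\theta-K_0 .
\]
The symbol $P$ of $K_0$ vanishes only at $\pm\pi s$, and $|P|$ is comparable to the distance to these two points. Let $G(x,y)=G(x-y)$ be the convolution kernel with symbol $1/P$.

\begin{fact}[\cite{K,KOS}]\label{f:dimer}
There is a translation invariant law $\pr$ on height functions modulo constants, with mean slope $s$ and entropy $S_2(p)$ per site, which is uniform in any finite region given the rest, and such that
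\begin{equation}\label{eq:det}
 \E\,e^{\theta\cdot b}=\det(1+VG),\qquad\text{where }\theta\cdot b=\sum_{x,j}\theta_j(x)b_j(x).
\end{equation}
Moreover $G(x)=\re\big(e^{i\pi s\cdot x}/l(x)\big)+O(|x|^{-2})$ for a real linear bijection $l:\R^2\to\mathbb C$.
\end{fact}

We normalize $h(0)=0$. Every height function $f$ on $\Lambda_N$ within $\eta N$ of a plane of slope $s$ satisfies
\begin{equation}\label{eq:pattern}
 \pr(h-f\text{ is constant on }\Lambda_N)\geq\exp\big(-N^2(S_2(p)+o(1))\big),
\end{equation}
with $o(1)$ as in \eqref{eq:stack}. Indeed, with probability at least $1/2$, we have $|\varphi|\leq\eta N$ on the concentric square of side $(1+C\eta)N$ (see Corollary~\ref{cor:rough} below). Such boundary values can be joined to a vertical translate of $f$ by Lipschitz extension. They admit at most $\exp(N^2(S_2(p)+o(1)))$ fillings \cite{CKP}, all equally likely.

The next lemma separates events occurring in many different squares. Let $Q$ be a square of side $L$, and $Q^\circ$ the concentric square of side $L/3$. Say that $h$ is \emph{flat} on $Q$ if $\max_Q\varphi-\min_Q\varphi\leq\log^3L$, and put
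\[
 \gamma_L=\pr\Big(\min_{Q^\circ}\varphi-\max_{\partial Q}\varphi>\log^3L\Big).
\]

\begin{lem}\label{lem:swap}
Let $h,h'$ be independent with law $\pr$, and let $Q_1,\dots,Q_k$ be disjoint squares of side $L$. If each event $E_i$ depends only on the increments of $h$ and $h'$ in $Q_i^\circ$, then
\[
 \gamma_L^{2k}\;\pr\big(\text{for all }i,\ E_i\text{ holds and }h,h'\text{ are flat on }Q_i\big)\leq\prod_i\pr(E_i).
\]
\end{lem}

\begin{proof}
The superposition of the dimer covers of $h$ and of another height function $f$ consists of double edges and disjoint curves, which are the level lines of $f-h$. If some closed curve in $Q$ surrounds $Q^\circ$, take the outermost one and exchange the two covers strictly inside it. Otherwise do nothing. This operation does not change the superposition, so it is an involution. It acts only inside $Q$, so it preserves $\pr\otimes\pr$.

If $h$ is flat on $Q$ and $f$ realizes the event defining $\gamma_L$, then $\min_{Q^\circ}(f-h)>\max_{\partial Q}(f-h)$. In this case such a curve exists, and the increments of $h$ and $f$ in $Q^\circ$ are exchanged.

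Take further independent samples $f_i,f_i'$, for $1\leq i\leq k$, and apply the involution of $Q_i$ to $(h,f_i)$ and to $(h',f_i')$. The composition preserves the product measure. Consider the event of the statement, intersected with the $2k$ events of probability $\gamma_L$ for the new samples. Its image is contained in the event that $(f_i,f_i')$ realizes $E_i$ for every $i$.
\end{proof}

\section{Asymptotics of exponential moments}\label{sec:mom}

We begin with a rough bound, valid for supports of any size.

\begin{lem}\label{lem:rough}
If $|\theta_j(x)|\leq1$ for all $x,j$, and $0<\kappa<1/2$, then
\[
 \log\E\,e^{\theta\cdot(b-s)}\leq C\|\theta\|_2^2\log(1/\kappa)+C\kappa\|\theta\|_1 .
\]
\end{lem}

\begin{proof}
On the support of $\theta$, let $B=|\theta|^{-1/2}VG|\theta|^{1/2}$. Write $B=B'+B''$, where $B'$ is obtained by restricting the Fourier integral for $G$ to the $\kappa$-neighbourhood of $\pm\pi s$. Being an integral of matrices of rank one, $B'$ has trace norm at most $C\kappa\|\theta\|_1$. By Parseval's identity, $\|B''\|_{HS}^2\leq C\|\theta\|_2^2\log(1/\kappa)$.

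In an orthonormal basis in which $B$ is triangular, each eigenvalue $z$ is the sum of diagonal entries $z'$ of $B'$ and $z''$ of $B''$, and
\[
 \log|1+z|-\re z\leq\min(2|z|,|z|^2/2)\leq4|z'|+2|z''|^2 .
\]
Sum over the eigenvalues and use \eqref{eq:det}, noting that $\operatorname{tr}B=\sum_{x,j} p_j(e^{\theta_j(x)}-1)=\theta\cdot s+O(\|\theta\|_2^2)$.
\end{proof}

Regard $p_3$ as $1-p_1-p_2$, and introduce the positive definite matrix
\[
 A_{ij}=\frac{\partial\log c_i}{\partial p_j}=\pi(\delta_{ij}\cot\pi p_i+\cot\pi p_3).
\]
Since the angles $\pi p_i$ add up to $\pi$, we have
\begin{equation}\label{eq:detA}
 \det A=\pi^2 .
\end{equation}
This identity is the reason why our constants do not depend on $p$.

From now on we use the norm $|x|=(x\cdot A^{-1}x)^{1/2}$ on the plane, and write $\br x=1+|x|$. Fix a smooth radial probability density $\rho$ supported in the unit ball, and let $\rho_r^x(y)=r^{-2}\rho((y-x)/r)$. Functions on $\Z^2$ are extended to be constant on the unit squares centred at lattice points. For $x\in\Z^2$ and $r\geq1$, put $\varphi_r(x)=\int\varphi\rho^x_r$. Then $|\varphi_r(x)-\varphi(x)|\leq Cr$.

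\begin{cor}\label{cor:rough}
Let $L$ and $R$ be large.
\begin{enumerate}
\item[(i)] The probability that $h$ is flat on none of $k$ given disjoint squares of side $L$ is at most $\exp(-\frac k2\log^3L)$.
\item[(ii)] For fixed $\eps\in(0,1)$ and $|x-y|\leq CR^{1-\eps}$, we have $\pr(|\varphi_R(x)-\varphi_R(y)|>1)\leq\exp(-R^{\eps}/2)$.
\end{enumerate}
\end{cor}

\begin{proof}
(i) Choose two points $x_i,y_i$ in each square, in one of $L^{4k}$ ways. The unit electrical currents between them, inside the squares, give $\sum_i(\varphi(x_i)-\varphi(y_i))=\theta\cdot(b-s)$ with $|\theta_j|\leq1$ and $\|\theta\|_2^2\leq Ck\log L$. Apply Lemma~\ref{lem:rough} with $\kappa=L^{-2}$, and Markov's inequality.

(ii) We have $R^\eps(\varphi_R(x)-\varphi_R(y))=\theta\cdot(b-s)$ with $|\theta|\leq C/R$, supported on $O(R^2)$ sites. Apply the lemma to $\pm\theta$ with $\kappa=1/R$.
\end{proof}

We turn to the sharp estimate. For a smooth compactly supported $g:\R^2\to\R$, set
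\[
 X(g)=-\int\varphi\,\dv(A\nabla g),\qquad \cE(g,g')=\int\nabla g\cdot A\nabla g',\qquad\cE(g)=\cE(g,g).
\]
By the divergence theorem, $X(g)=\theta\cdot(b-s)$, where $\theta_j(x)$ is the flux of $A\nabla g$ through the unit segment dual to the edge carrying $b_j(x)$. For $x\in\Z^2$, let
\[
 m(x)=\sup_{\|y-x\|_\infty\leq2}\big(|\nabla g(y)|+|\nabla^2g(y)|^{1/2}\big),\qquad\|m\|=\|m\|_{\ell^{9/4}(\Z^2)} .
\]
Then $\theta=A\nabla g+O(m^2)$. The determinant \eqref{eq:det} is positive, so $G_\theta=G(1+VG)^{-1}$ is well defined.

\begin{prop}\label{prop:gauss}
If $\|m\|$ is smaller than a suitable constant, then $|G_\theta(x,y)|\leq C\br{x-y}^{-1}$ for all $x,y$, and
\[
 \log\E\,e^{X(g)}=\tfrac12\cE(g)+O(\|m\|^3).
\]
\end{prop}

\begin{proof}
\emph{An approximate inverse.} Let $(\chi f)(x)=(f(x+e_1)-\bar\omega_2f(x))/(\omega_2-\bar\omega_2)$ and $G_+=\chi G$. Since $\chi+\bar\chi=1$ and $G$ is real, $G=2\re G_+$. The operator $\chi$ fixes $e^{i\pi s\cdot x}$ and kills $e^{-i\pi s\cdot x}$. Fact~\ref{f:dimer} therefore gives
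\[
 G_+(x)=O(\br x^{-1}),\qquad D_j(x):=G_+(x+u_j)-\omega_jG_+(x)=O(\br x^{-2}).
\]
Define
\[
 \Omega(x,y)=e^{i\pi(g(x)-g(y))},\qquad\tilde G(x,y)=2\re\big(\Omega(x,y)G_+(x-y)\big),
\]
\[
 \alpha_j(x)=e^{\theta_j(x)}\Omega(x+u_j,x)-1,\qquad\beta=c_1\omega_1\alpha_1+c_2\omega_2\alpha_2 .
\]
As $K_0G_+=\chi$, we have $K_\theta\tilde G=1+E$, where
\begin{equation}\label{eq:E}
 E(x,y)=2\re\Big[(\Omega-1)\chi(x,y)-\Omega\sum_jc_j\alpha_j(x)D_j(x-y)-\Omega\,\beta(x)G_+(x-y)\Big]
\end{equation}
and $\Omega=\Omega(x,y)$. Up to $O(m^2)$, the number $\alpha_j$ is the derivative of $\log(c_j\omega_j)$ with respect to $s$ in the direction $\nabla g$. Differentiating $c_1\omega_1+c_2\omega_2=1$ shows that $\beta=O(m^2)$. Hence
\[
 |E(x,y)|\leq Cm(x)\br{x-y}^{-2}+Cm(x)^2\br{x-y}^{-1}.
\]

A function which tends to zero at infinity and is killed by $K_0$ vanishes, because its Fourier transform is supported on two points. Applied to the columns of $\tilde G-G(1+E-V\tilde G)$, this gives
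\begin{equation}\label{eq:res}
 G_\theta=\tilde G-G_\theta E=\tilde G-\tilde GE+G_\theta E^2 .
\end{equation}
Let $\tilde m=m*\br\cdot^{-2}+m^2*\br\cdot^{-1}$. Then $m\leq\tilde m$, and Young's inequality gives $\|\tilde m\|_\infty\leq\|\tilde m\|_3\leq C\|m\|$. From $\br{x-z}\leq\br{x-y}+\br{y-z}$ we get
\begin{equation}\label{eq:conv}
 \sum_y\frac{|E(y,z)|}{\br{x-y}}\leq C\,\frac{\tilde m(x)+\tilde m(z)}{\br{x-z}} .
\end{equation}
For fixed $x$, the number $w=\sup_y\br{x-y}|G_\theta(x,y)|$ is finite, since $V$ has finitely many non-zero entries. By \eqref{eq:res} and \eqref{eq:conv}, $w\leq C+Cw\|m\|$. This proves the first assertion.

\emph{The mean slope.} Let $\E_\theta$ be the expectation under the law tilted by $e^{\theta\cdot b}$. Differentiating \eqref{eq:det} gives
\[
 \E_\theta b_j(x)=-c_je^{\theta_j(x)}G_\theta(x+u_j,x).
\]
Insert the second form of \eqref{eq:res}, and linearize as follows. Expand $e^{\theta_j(x)}\tilde G(x+u_j,x)$ to first order in $\nabla g(x)$. In the sum $(\tilde GE)(x+u_j,x)=\sum_y\tilde G(x+u_j,y)E(y,x)$, replace $\alpha_j(y)$ and $(\Omega-1)\chi$ by their linear parts in $\nabla g(y)$, drop $\beta$, and replace the other factors $\Omega$ and the prefactor $e^{\theta_j(x)}$ by $1$. Finally drop $G_\theta E^2$. What remains is
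\[
 s+\sum_y\Gamma(x-y)\nabla g(y),
\]
where the matrix kernel $\Gamma(x)=O(\br x^{-3})$ does not depend on $g$.

To bound the errors, we apply to $g$ and to $\nabla g$ the classical inequality
\[
 |f(x)-f(y)|\leq C\int_{|z-x|\leq|x-y|}|\nabla f(z)|\big(|z-x|^{-1}+|z-y|^{-1}\big)\dd z .
\]
It yields
\[
 |\Omega(x,y)-1|\leq C\br{x-y}(\tilde m(x)+\tilde m(y)),\qquad
 \sum_y\frac{|\nabla g(y)-\nabla g(x)|}{\br{x-y}^3}\leq C\sum_y\frac{m(y)^2}{\br{x-y}^2}.
\]
The first bound controls the replacement of $\Omega$ by $1$, and the second lets us replace $\nabla g(y)$ by $\nabla g(x)$. The term $\beta$ and the Taylor remainders contribute at most $C\sum_y m(y)^2\br{x-y}^{-2}$, and $G_\theta E^2$ is controlled by \eqref{eq:conv}. With $\bar\Gamma=\sum_x\Gamma(x)$, we obtain
\begin{equation}\label{eq:mean}
 |\E_\theta b(x)-s-\bar\Gamma\nabla g(x)|\leq C\sum_y\frac{m(y)(\tilde m(x)+\tilde m(y))}{\br{x-y}^2}.
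\end{equation}

We claim that $\bar\Gamma$ is the identity. Repeat the construction with $g(x)=v\cdot x$ for a small vector $v$, and with the constant $\theta$ for which $K_\theta$ is the operator of slope $s+v$. Now $\beta=0$ and all operators are convolutions. The symbols of the $D_j$ are bounded, so the symbol of $E$ is $O(|v|)$. By Fourier transform, \eqref{eq:res} holds with the kernel $G$ of slope $s+v$ in place of $G_\theta$, and its last term is $O(|v|^2)$. The same linearization, with $|\Omega-1|\leq C\min(1,|v|\br{x-y})$, gives
\[
 s+v=s+\bar\Gamma v+O\big(|v|^2\log(1/|v|)\big),
\]
which proves the claim.

\emph{Integration.} Apply \eqref{eq:mean} to $tg$ for $0\leq t\leq1$, multiply by $\theta(x)=O(m(x))$, and sum over $x$. The total error is at most $C\sum m\tilde m^2\leq C\|m\|^3$. Therefore
\[
 \frac{\mathrm d}{\mathrm dt}\log\E\,e^{tX(g)}=t\sum_x\theta(x)\cdot\nabla g(x)+O(\|m\|^3)=t\,\cE(g)+O(\|m\|^3).\qedhere
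\]
\end{proof}

For $1\leq r\leq R$, let $g^x_{r,R}$ be the solution of $-\dv(A\nabla g)=\rho_r^x-\rho_R^x$ which is radial around $x$ and vanishes at distance $R$. Then $X(g^x_{r,R})=\varphi_r(x)-\varphi_R(x)$. By \eqref{eq:detA}, the fundamental solution is $-(2\pi^2)^{-1}\log|y|$, so
\[
 0\leq g^x_{r,R}(y)=\frac1{2\pi^2}\log_+\frac R{\max(r,|y-x|)}+O(1),\qquad m(y)\leq\frac C{r+|y-x|}.
\]
In particular $\|m\|\to0$ as $r\to\infty$, uniformly in $R$. Since $\cE(g,g^y_{r,R})=\int g\,(\rho_r^y-\rho_R^y)$, we get the following.

\begin{cor}\label{cor:gauss}
Let $g$ be a linear combination, with bounded coefficients, of a bounded number of functions $g^x_{r,R}$. Then $\log\E e^{X(g)}=\frac12\cE(g)+o(1)$, uniformly as the smallest radius tends to infinity. Moreover,
\begin{align*}
 2\pi^2\cE(g^x_{r,R},g^x_{r',R'})&=\text{length of }[\log r,\log R]\cap[\log r',\log R']+O(1),\\
 2\pi^2\cE(g^x_{r,R},g^y_{r,R'})&\leq\log_+\big(R/\br{x-y}\big)+O(1).
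\end{align*}
\end{cor}

We can now bound the price paid in Lemma~\ref{lem:swap}.

\begin{cor}\label{cor:bump}
For large $L$, we have $\gamma_L\geq\exp(-C\log^6L)$.
\end{cor}

\begin{proof}
Let $\ell=\log L$. Let $g$ be $2\ell^3$ times a fixed smooth function dilated by $L$, equal to $1$ near $Q^\circ$ and to $0$ near $\partial Q$ and outside $Q$. Then $\cE(g)\leq C\ell^6$ and $\|m\|\to0$. For $x\in Q^\circ\cup\partial Q$, put $Y(x)=\varphi_\ell(x)-\varphi_{L^2}(x)$. We have $\cE(g,g^x_{\ell,L^2})=g(x)+o(1)$.

Under the law tilted by $e^{X(g)}$, Proposition~\ref{prop:gauss} shows that $e^{\pm(Y(x)-g(x))}$ has mean at most $L^C$. So, with tilted probability at least $1/2$, we have $|Y(x)-g(x)|\leq\ell^2$ for all these $x$. The density of the tilted law has second moment $e^{\cE(g)+o(1)}$. By the Cauchy--Schwarz inequality, the same event has probability at least $e^{-C\ell^6}$ under $\pr$.

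By Corollary~\ref{cor:rough}(ii), $\varphi_{L^2}$ varies by at most $1$ on $Q$, except with probability $L^4e^{-L/2}$. Since $|\varphi-\varphi_\ell|\leq C\ell$, the result follows.
\end{proof}

\section{Limit Shape}\label{sec:shape}

Following Shlosman \cite{Shl}, define
\[
 \cW=\{y\in\R_+^4:\ y\cdot\nu<S(\nu)\text{ for some }\nu\in\R_+^4\},
\]
and let $v$ be its volume. If $y\in\cW$, then $\cR(y_1,y_2,y_3)>0$, because $F\geq0$. Jensen's formula in \eqref{eq:ronkin} gives $\cR\leq\log\max(e^{-y_1}+e^{-y_2},e^{-y_3})$. By symmetry,
\begin{equation}\label{eq:tent}
 e^{-y_i}+e^{-y_j}>1\qquad(y\in\cW,\ i\neq j).
\end{equation}
Thus the three smaller coordinates decay exponentially in the largest one, and $v<\infty$.

\begin{thm}\label{thm:shape}
Let $I_n$ be the diagram of a uniform solid partition of $n$. The volume of the symmetric difference between $n^{-1/4}I_n$ and $v^{-1/4}\cW$ tends to $0$ in probability.
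\end{thm}

\begin{proof}
The profile of $3\cW$ is the convex function $u_*(y)=\max_\nu(3S(\nu)-y\cdot\nu)$, where $\nu\in\R_+^4$ has coordinate sum $1$. By \eqref{eq:tent}, $u_*-u_0$ tends to $0$ at infinity. Set
\[
 \Delta(y,\nu)=\tfrac13\big(u_*(y)+y\cdot\nu\big)-S(\nu)\geq0 .
\]
Where $u_*$ is differentiable, $\Delta(y,\cdot)$ vanishes exactly at $\nu_{u_*}(y)$. Also $\Delta(y,\nu_{u_0})=(u_*-u_0)/3$, whose integral is $27v$. For a bounded profile $u$, integration by parts in dimension three gives $\int y\cdot(\nu_u-\nu_{u_0})\dd y=3\Vol(u)$. Hence
\begin{equation}\label{eq:calib}
 \Ent(u)-\Vol(u)=27v-\int\Delta(y,\nu_u)\dd y .
\end{equation}
For $u=\max(u_0,u_*-\delta)$ the last integral tends to $0$ with $\delta$. So $A_*=27v$, and in particular $v>0$.

Suppose that bounded profiles $u_k$ satisfy $\Vol(u_k)\leq81v$ and $\int\Delta(y,\nu_{u_k})\dd y\to0$. Along a subsequence, $\nabla u_k\to\nabla u_*$ almost everywhere, and $u_k\to u_*+c$ locally uniformly. The constant $c$ is zero, because $u_*+c-u_0$ is non-negative and integrable. Since $\Vol(u_*)=81v$, it follows that $\|u_k-u_*\|_1\to0$. Consequently, for every $\eps>0$ there is $c_\eps>0$ such that every bounded profile with $\Vol(u)\leq81v$ and $\|u-u_*\|_1\geq\eps$ has $\Ent(u)\leq108v-c_\eps$.

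Let $N=\lceil(n/81v)^{1/4}\rceil$. By Fact~\ref{f:kr}(i), there are $\exp(N^3(108v+o(1)))$ solid partitions of $n$. Apply Fact~\ref{f:kr}(ii) with $M=RN$ and $t=R^{-1/2}/N$. For a large fixed integer $R$, the fibres have at most $\exp(c_\eps N^3/2)$ elements. By Fact~\ref{f:ldp}, with probability tending to one, the image $J$ of $I_n$ is such that $J/N$ differs from $3\cW$ by a volume less than $\eps$. As $J\subset I_n$ and $n\leq81vN^4$, the same holds for $I_n/N$ with $2\eps$.
\end{proof}

\section{Repulsion}\label{sec:rep}

The shape of $\cW$ near a coordinate hyperplane is governed by $F(p,a)$ for large $a$. The following is our main estimate.

\begin{thm}\label{thm:rep}
As $a\to\infty$, uniformly for $p$ in compact subsets of the interior of $T$,
\[
 F(p,a)=e^{-\pi a+o(a)} .
\]
\end{thm}

Here is where the constant comes from. In a square of side $\xi$, the difference of two independent layers deviates from its average by up to about $\frac2\pi\log\xi$. Layers at distance $a$ therefore start to meet at the scale $\xi=e^{\pi a/2}$, and keeping them apart costs about one unit of entropy per square of this size.

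\subsection{The upper bound on $F$}

We build layers that share their large scale shape, and then sort them. Fix $\eps\in(0,1/4)$, and put $\xi=e^{\pi a/2}$, $\xi'=\lfloor\xi^{1-\eps}\rfloor$ and $r=\sqrt a$. We take $a$ large, and then let $N\to\infty$.

Let $\Psi$ be the family of the integers $\lfloor\varphi_\xi(z)\rfloor$, for $z\in\xi'\Z^2\cap[0,N]^2$. The value at the origin and the differences of neighbouring values are $O(\xi)$. So its Shannon entropy satisfies $H(\Psi)\leq C(N/\xi')^2\log\xi$.

Sample $\Psi$, and then $h^1,\dots,h^N$ independently from the conditional law of $h$ given $\Psi$. Each $h^j$ has law $\pr$. Let $t_1,\dots,t_N$ be independent and uniform in $\Lambda_{\xi'}$, and define on $\Lambda_N$
\[
 h_j(x)=h^j(x+t_j)+\lfloor aj-s\cdot t_j\rfloor .
\]
Conditioning on $\Psi$ and on the $t_j$ gives
\begin{equation}\label{eq:ent}
 H(h_1,\dots,h_N)\geq N\big(N^2S_2(p)-o(N^2)-H(\Psi)\big).
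\end{equation}

\begin{lem}\label{lem:inv}
For all $x\in\Lambda_N$ and all $j$, the number $\iota_j(x)$ of indices $k>j$ with $h_k(x)<h_j(x)$ has mean at most $\xi^{-2+3\eps}$.
\end{lem}

\begin{proof}
Put $Y=\varphi_r-\varphi_\xi$. Corollary~\ref{cor:gauss} gives $\E e^{\pm2\pi(Y(y)+Y(y'))}\leq C\xi^4\br{y-y'}^{-2}$ for $|y-y'|\leq\xi$. So the averages $Z_\pm$ of $e^{\pm2\pi Y(x+t)}$ over $t\in\Lambda_{\xi'}$ satisfy $\E Z_\pm^2\leq C\xi^{2+2\eps}\log\xi$. Let $Y_j$ be the value of $Y$ for $h^j$ at $x+t_j$. For $j\neq k$, conditional independence and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:pair}
 \E\,e^{2\pi(Y_j-Y_k)}=\E\big[\E(Z_+|\Psi)\,\E(Z_-|\Psi)\big]\leq C\xi^{2+2\eps}\log\xi .
\end{equation}

Let $z$ be a point of the grid defining $\Psi$ which is nearest to $x$, and let $\delta_j=\varphi^j_\xi(x+t_j)-\varphi^j_\xi(z)$. The integer $\lfloor\varphi_\xi^j(z)\rfloor$ does not depend on $j$. Hence $h_k(x)<h_j(x)$ implies
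\[
 Y_j-Y_k+\delta_j-\delta_k\geq a(k-j)-Cr .
\]
The left side is always $O(\xi)$, so only $O(\xi)$ values of $k$ matter. By Corollary~\ref{cor:rough}(ii), $|\delta_j|$ and $|\delta_k|$ are at most $1$ except with probability $2\exp(-\xi^\eps/2)$. Apply Markov's inequality to \eqref{eq:pair} and sum over $k$, using $e^{-2\pi a}=\xi^{-4}$ and $e^{Cr}=\xi^{o(1)}$.
\end{proof}

At each point $x$, rearrange $h_1(x),\dots,h_N(x)$ in increasing order. Order statistics are built from maxima and minima, so the result $h^*$ is a stack of height functions. The original family can be recovered from $h^*$ and the numbers $\iota_j(x)$. A non-negative integer variable of mean at most $q<1/2$ has entropy $O(q\log(1/q))$. With \eqref{eq:ent} and Lemma~\ref{lem:inv}, this gives
\[
 H(h^*)\geq N^3\big(S_2(p)-\xi^{-2+4\eps}\big)-o(N^3).
\]

Fix $\eta>0$. By Corollary~\ref{cor:rough}(i), with probability tending to one, every $h_j$ is within $\eta N$ of $s\cdot x+aj$. Sorting preserves this property, so that $h^*\in\Sigma(N,\eta)$. As $h^*$ takes at most $e^{O(N^3)}$ values, $H(h^*)\leq\log|\Sigma(N,\eta)|+o(N^3)$. By \eqref{eq:stack},
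\begin{equation}\label{eq:upper}
 F(p,a)\leq\xi^{-2+4\eps}=e^{-(1-2\eps)\pi a}.
\end{equation}

\subsection{High points}

Fix $\eps\in(0,1)$ and an integer $M\geq10$; constants may now depend on both. Let $h,h'$ be independent with law $\pr$, and put $\psi=\varphi-\varphi'$. For a large parameter $\xi$, call a site $z\in\Z^2$ \emph{empty} if
\[
 \psi_{\xi^{1/M}}(x)-\psi_{M\xi}(x)<\frac2\pi\Big(1-\frac5M\Big)\log\xi\qquad\text{for all $x\in\Z^2$ with }|x-z|\leq\xi .
\]
We must show that many sites are very unlikely to be empty together. For this purpose we write the second moment method as a pointwise inequality.

A \emph{normalized exponential} at $z$ is a variable $e^{X(g)-X'(g)}/\E e^{X(g)-X'(g)}$, where $X'$ refers to $h'$. Here $g$ is a combination of at most three functions $g^x_{r,R}$, with coefficients bounded by $2\pi$, with $|x-z|\leq\xi$ and with $\xi^{1/M}\leq r\leq R\leq M\xi$. The constant $1$ is included.

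\begin{lem}\label{lem:high}
There is a linear combination $\Theta_z=\sum_\alpha\lambda_\alpha e_\alpha$ of normalized exponentials at $z$ such that, as $\xi\to\infty$,
\[
 \Theta_z\geq\mathbf 1_{\{z\text{ is empty}\}},\qquad\sum_\alpha|\lambda_\alpha|\leq5,\qquad q:=\sum_\alpha\lambda_\alpha\to0 .
\]
\end{lem}

\begin{proof}
Let $t=(\log\xi)/M$, $r_j=e^{jt}$ and $J=M-3$. For $1\leq j\leq J$, put
\[
 Y_j(x)=\psi_{r_j}(x)-\psi_{r_J}(x),\qquad y_j=\tfrac2\pi(J-j)t,\qquad w_x=\frac{e^{2\pi Y_1(x)}}{\E e^{2\pi Y_1(x)}} .
\]
By Corollary~\ref{cor:gauss}, exponential moments are computed, up to factors $1+o(1)$, as for Gaussian variables with covariance $2\cE$. In this sense $Y_j(x)$ has variance $(J-j)t/\pi^2+O(1)$, and this is also its covariance with $Y_1(x)$.

Let $Z$ range over the variables $Y_j(x)-y_j$ and $\psi_{r_J}(x)-\psi_{M\xi}(x)$, and let $B_x$ be the event that $|Z|\leq t/10$ for all of them. If $B_x$ holds for some $x$ with $|x-z|\leq\xi$, then $z$ is not empty, since $y_1-t/5\geq\frac2\pi(M-5)t$. So, if $W$ is the average of $w_x\mathbf 1_{B_x}$ over these $x$,
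\begin{equation}\label{eq:cheb}
 \mathbf 1_{\{z\text{ is empty}\}}\leq1-2W+W^2 .
\end{equation}

For the linear term we use
\[
 w_x\mathbf 1_{B_x}\geq w_x-\sum_{Z,\pm}w_x\,e^{(\pm Z-t/10)/M}.
\]
In the Gaussian computation, tilting by $w_x$ gives each $Z$ mean $O(1)$ and variance at most $Mt/\pi^2+O(1)$. Each term of the sum therefore has mean at most $C\exp\big(\frac tM(\frac1{2\pi^2}-\frac1{10})\big)=o(1)$.

For the quadratic term we bound $w_x\mathbf 1_{B_x}w_y\mathbf 1_{B_y}$ by a single exponential $U_{xy}$. If $|x-y|>2r_J$, take $U_{xy}=w_xw_y$. The two functions $g$ involved have disjoint supports, so $\E U_{xy}=1+o(1)$. Otherwise, let $j\geq1$ be the least index with $|x-y|\leq2r_j$, and take
\[
 U_{xy}=w_xw_y\exp\big(-2\pi(Y_j(x)-y_j-t/10)\big).
\]
The covariance of $Y_1(x)-Y_j(x)$ with $Y_1(y)$ is at most $t/\pi^2+O(1)$. Hence
\begin{align*}
 \log\E U_{xy}&\leq2(j-1)t+2(J-1)t+4t-4(J-1)t+4(J-j)t+\tfrac\pi5t+O(1)\\
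 &\leq2(J-j)t+5t+O(1).
\end{align*}
The proportion of pairs with a given $j$ is at most $C(r_j/\xi)^2=Ce^{-2(J-j)t-6t}$. So these pairs contribute $O(e^{-t})$ in total.

Substituting the two bounds into \eqref{eq:cheb} defines $\Theta_z$. Its coefficients have sum $1-2+1+o(1)$, and their absolute values have sum $4+o(1)$.
\end{proof}

\begin{lem}\label{lem:many}
Let $z_1,\dots,z_k$ be sites at mutual distances at least $c\,\xi^{1+\eps}$, with $k\leq\xi^{\eps/4}$. The probability that they are all empty is at most $4(o(1))^k$, uniformly as $\xi\to\infty$.
\end{lem}

\begin{proof}
We bound $\E\prod_i\Theta_{z_i}$, using decoupling parameters as in a cluster expansion. Choose one exponential in each factor. For the sample $h$, this gives weights $\theta^i$ with disjoint supports and $\|\theta^i\|_1\leq C\xi$, and operators $V_i=K_{\theta^i}-K_0$. Factoring out the diagonal blocks in \eqref{eq:det},
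\[
 \det\Big(1+\sum_iV_iG\Big)=\det(1+B)\prod_i\det(1+V_iG).
\]
Here $B(x,y)=(V_iG_{\theta^i})(x,y)$ if $x$ is in the support of $\theta^i$ and $y$ is in another support, and the diagonal blocks of $B$ are zero. Proposition~\ref{prop:gauss} gives $|B(x,y)|\leq C|\theta^i(x)|\xi^{-1-\eps}$.

Multiply the rows of block $i$ by a complex number $\tau_i$, with $|\tau_i|\leq\Xi:=\xi^{\eps/2}$. The sum over the rows of the largest entry in the row is at most $Ck\xi^{-\eps/2}\leq1/2$. Expanding in principal minors shows that the modified determinant $\det(1+B_\tau)$ has modulus at most $2$. Setting $\tau_i=0$ removes block $i$ from it. The same holds for $h'$, with weights $-\theta^i$ and a matrix $B'$.

For $D\subset\{1,\dots,k\}$, keep only the blocks in $D$ and define the polynomial
\[
 \Phi_D(\tau)=\sum_{(\alpha_i)_{i\in D}}\Big(\prod_{i\in D}\lambda_{\alpha_i}\Big)\det(1+B_\tau)\det(1+B'_\tau).
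\]
It is bounded by $4\cdot5^{|D|}$ on the polydisc of radius $\Xi$. Write $\Phi=\Phi_{\{1,\dots,k\}}$. Then $\E\prod_i\Theta_{z_i}=\Phi(1,\dots,1)$, and setting $\tau_i=0$ for all $i\notin D$ turns $\Phi$ into $q^{k-|D|}\Phi_D$. Group the monomials of $\Phi$ according to the set $D$ of variables they contain. Cauchy's estimates give
\[
 \Phi(1,\dots,1)\leq\sum_D|q|^{k-|D|}\cdot4\Big(\frac5{\Xi-1}\Big)^{|D|}=4\Big(|q|+\frac5{\Xi-1}\Big)^k.\qedhere
\]
\end{proof}

\subsection{The lower bound on $F$ and proof of Theorem~\ref{thm:rep}}

Now let $\log\xi=(1+\eps)\pi a/2$ and $L=\lceil\xi^{1+2\eps}\rceil$.

\begin{prop}\label{prop:two}
Let $\mathcal A_N$ be the event that, after adding a suitable integer to $h'$, the gap $h'-h$ is non-negative on $\Lambda_N$ and has average at most $(1+\eps/4)a$ there. If $a$ is large, then $\pr(\mathcal A_N)\leq\exp(-N^2/L^2)$ for all large $N$.
\end{prop}

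\begin{proof}
In a square $Q$ of side $L$, mark $k_0=\lceil\log^7L\rceil$ sites near the centre, on a horizontal line, with spacing $\lceil\xi^{1+\eps}\rceil$. Call $Q$ \emph{poor} if at least $\eps k_0/10$ of them are empty. This event depends only on the increments in $Q^\circ$. By Lemma~\ref{lem:many}, its probability is at most $2^{k_0}\cdot4(o(1))^{\eps k_0/10}\leq e^{-k_0}$. Lemma~\ref{lem:swap} and Corollary~\ref{cor:bump} then show that, for any $k$ disjoint squares,
\begin{equation}\label{eq:poor}
 \pr(\text{all are poor, and $h,h'$ are flat on all})\leq\big(e^{-k_0}\gamma_L^{-2}\big)^k\leq e^{-k\log^3L}.
\end{equation}

We next show that $\mathcal A_N$ forces many squares to be poor. Let $\rho_*^z=\sup_{|x-z|\leq\xi}\rho^x_{M\xi}$. Its integral is at most $1+C_0/M$, with $C_0$ independent of $M$. On $\mathcal A_N$, put $\sigma(z)=\int(h'-h)\rho^z_*$ for the marked sites $z$ of squares contained in $\Lambda_N$. Since the gap is non-negative, we have for $|x-z|\leq\xi$
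\[
 \psi_{\xi^{1/M}}(x)-\psi_{M\xi}(x)\leq\int(h'-h)\rho^x_{M\xi}\leq\sigma(z).
\]
So $z$ is empty as soon as $\sigma(z)<(1-5/M)(1+\eps)a$.

There are $L^2$ grids of squares of side $L$, each with $k_1=(1+o(1))N^2/L^2$ squares inside $\Lambda_N$. Averaging over the grids, we find one for which the mean of $\sigma$ over the marked sites is at most $(1+C_0/M+o(1))(1+\eps/4)a$. Choose $M=M(\eps)$ so large that this is at most $(1+\eps/3)a$, and that $(1-5/M)(1+\eps)\geq1+2\eps/3$. By Markov's inequality, a proportion at least $\eps/5$ of the marked sites are empty. Hence at least $\eps k_1/10$ squares are poor.

It follows that there are at least $\eps k_1/30$ squares of one of the following three kinds: poor with both samples flat, or with $h$ not flat, or with $h'$ not flat. By \eqref{eq:poor} and Corollary~\ref{cor:rough}(i),
\[
 \pr(\mathcal A_N)\leq3L^2\,2^{k_1}\exp\Big(-\frac{\eps k_1}{60}\log^3L\Big)\leq e^{-N^2/L^2}.\qedhere
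\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rep}]
In a stack of $\Sigma(N,\eta)$, the average gaps between consecutive layers add up to at most $(a+2\eta)N$. For small $\eta$ and large $N$, at least $\eps N/6$ of them are at most $(1+\eps/4)a$. We can thus choose, in one of at most $2^N$ ways, a family of at least $\eps N/12$ disjoint pairs of consecutive layers which realize $\mathcal A_N$.

Forget all other ordering constraints. The layers are determined by their increments and by $e^{o(N^3)}$ choices of additive constants. By \eqref{eq:pattern} and Proposition~\ref{prop:two},
\[
 |\Sigma(N,\eta)|\leq\exp\big(N^3(S_2(p)+o(1))\big)\,\pr(\mathcal A_N)^{\eps N/12}
 \leq\exp\Big(N^3\Big(S_2(p)-\frac\eps{12L^2}+o(1)\Big)\Big).
\]
So \eqref{eq:stack} gives $F(p,a)\geq\eps/(12L^2)$, where $\log L^2=(1+\eps)(1+2\eps)\pi a+o(1)$. Together with \eqref{eq:upper}, and since $\eps$ is arbitrary, this proves the theorem.
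\end{proof}

\section{The frozen boundary}\label{sec:edge}

Above a point $x\in(0,\infty)^3$, the body $\cW$ is the interval from $0$ to
\begin{equation}\label{eq:w}
 w(x)=\sup_{p\in T,\ a>0}\frac{S_2(p)-p\cdot x-F(p,a)}a .
\end{equation}
By Theorem~\ref{thm:shape}, the limit shape of solid partitions is the graph of $\cL(x)=v^{-1/4}w(v^{1/4}x)$. Put
\[
 d(x)=v^{-1/4}\cR(v^{1/4}x).
\]
By \eqref{eq:ronkin}, $d(x+t(1,1,1))=d(x)-t$. So $x+d(x)(1,1,1)$ lies on the surface $\{d=0\}$, which is a dilate of the limit shape of plane partitions \cite{CK,OR}.

\begin{thm}\label{thm:edge}
For $x\in(0,\infty)^3$, we have $\cL(x)>0$ if and only if $d(x)>0$. Let $x_0\in(0,\infty)^3$ satisfy $d(x_0)=0$. As $x\to x_0$ with $d(x)>0$,
\[
 \cL(x)\sim\frac{\pi\,d(x)}{\log(1/d(x))}.
\]
\end{thm}

\begin{proof}
Both statements are invariant under dilation, so we prove them for $w$ and $\cR$. A positive term in \eqref{eq:w} requires $S_2(p)>p\cdot x\geq\min_ix_i$. This implies $\cR(x)>0$. It also confines $p$ to a compact subset of the interior of $T$, locally uniformly in $x$, so that Theorem~\ref{thm:rep} applies. Conversely, if $\cR(x)>0$, a maximizer $p$ in \eqref{eq:ronkin} and a large $a$ give a positive term.

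Let $\delta=\cR(x)\downarrow0$ and $a_\pm=(1\pm\eps)\pi^{-1}\log(1/\delta)$. Taking the same maximizer and $a=a_+$, we have $F(p,a_+)=o(\delta)$. Hence $w(x)\geq(1-o(1))\delta/a_+$.

For $a\leq a_-$ and $p$ in the compact set above, $F(p,a)\geq F(p,a_-)>\delta$ once $\delta$ is small, and the term in \eqref{eq:w} is negative. For $a>a_-$, it is at most $\delta/a_-$. Hence $w(x)\leq\delta/a_-$, and we let $\eps\to0$.
\end{proof}

\begin{rem}
The unknown volume $v$, which determines the growth constant $4v^{1/4}$ of solid partitions, does not appear in the law. The limit shape is tangent to the coordinate hyperplane along the frozen boundary, but it is not of class $C^{1,\alpha}$ there for any $\alpha>0$.
\end{rem}

\section{Appendix: The entropy of a stack}

We explain \eqref{eq:stack}. Let $\nu=(p,a)$, and let $\Pi$ be the piece of the hyperplane $\nu^\perp$ whose layer coordinates $(x_1,x_2,j)$ fill the unit cube. The flux of $(1,1,1,0)$ through $\Pi$ is $1=\nu\cdot(1,1,1,0)$, so the vector area of $\Pi$ is $\nu$.

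Consider the ideals which agree with the half-space $\nu\cdot y\leq0$ off the lines parallel to $\one$ that meet $N\Pi$. By the variational principle with affine boundary values \cite[Theorem 8.5]{L}, there are $\exp(N^3(S(\nu)+o(1)))$ of them. By strict convexity of the surface tension \cite{Sh,L}, almost all of them stay within $o(N)$ of the hyperplane.

Conversely, since $\nu$ has positive coordinates, Lipschitz extension joins any ideal which is within $O(\eta N)$ of the hyperplane on these lines to the half-space, over a collar of width $O(\eta N)$. So the number of possible traces of such ideals on these lines is also $\exp(N^3(S(\nu)+o(1)))$, as $N\to\infty$ and then $\eta\to0$.

Finally, $\Sigma(N,\eta)$ counts the traces on the lines through $N\Pi$ parallel to $(1,1,1,0)$. Within $O(\eta N)$ of the hyperplane, the two cylinders differ only in a collar made of $O(\eta N^3)$ lines parallel to $\one$. The height on such a line has two possible values given the height on a neighbouring line. The two counts therefore agree up to a factor $\exp(O(\eta N^3))$, which gives \eqref{eq:stack}.

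\end{document}
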